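# Equivariant expectations and weak containment for locally compact quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a locally compact quantum group act on an inclusion $A\subseteq B$ of von Neumann algebras. We prove that an equivariant conditional expectation $B\to A$ exists if and only if $L^2A$ is weakly contained in $L^2B$ as an equivariant correspondence. This settles the problem of De Commer and De Ro on amenable versus strongly amenable inclusions. It extends the theorems of Bekka on amenable representations and of Bearden and Crann on amenable actions to all locally compact quantum groups. The proof starts from the smoothing argument of Daws and Runde.

## 1. The problem and the result

Let $\mathbb G=(M,\Delta)$ be a locally compact quantum group, and let $H=L^2(\mathbb G)$. A *$\mathbb G$-algebra* is a von Neumann algebra $N$ with an injective normal unital $*$-homomorphism $\alpha:N\to M\bar\otimes N$ satisfying $(\mathrm{id}\otimes\alpha)\alpha=(\Delta\otimes\mathrm{id})\alpha$.

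Write $(L^2N,J_N)$ for the standard form, and $\xi_\theta$ for the vector in its positive cone representing a normal state $\theta$. The action has a canonical unitary implementation $V_N\in M\bar\otimes\mathcal B(L^2N)$, recalled in Section 2. For $Y\in M\bar\otimes\mathcal B(K)$ and $\omega\in M_*$, put $Y(\omega)=(\omega\otimes\mathrm{id})(Y)$.

A unital completely positive (ucp) map $\Phi$ between $\mathbb G$-algebras is *equivariant* if
$$\Phi\big((\omega\otimes\mathrm{id})\alpha(b)\big)=(\omega\otimes\mathrm{id})\alpha(\Phi(b))\qquad\text{for all }\omega,b.$$
Such maps, and in particular conditional expectations, are **not** assumed normal.

Let $A\subseteq B$ be a unital inclusion of $\mathbb G$-algebras, the action on $B$ restricting to that on $A$. Following De Commer and De Ro [DD1, DD2], the inclusion is:

- *amenable* if there is an equivariant conditional expectation $B\to A$;
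- *strongly amenable* if $L^2A$ is weakly contained in $L^2B$ as a $\mathbb G$-equivariant $A$-$A$-correspondence.

They showed that strong amenability implies amenability. The problem is whether the converse holds.

### Best previous results

The converse was known in the following cases.

- **Trivial $\mathbb G$.** For $B=\mathcal B(L^2A)$ it is the theorem that injectivity implies semidiscreteness, going back to Connes [Co]. General inclusions were treated by Haagerup (unpublished), Pisier [P] in the semifinite case, and Bannon, Marrakchi and Ozawa [BMO].
- **Classical groups.** The case $A=\mathbb C$ is classical and includes Bekka's theorem [Be]. The case $B=L^\infty(G)\bar\otimes A$ follows from Bearden and Crann [BC]; see [DD1].
- **Compact or discrete $\mathbb G$.** De Commer and De Ro [DD2] proved it for $\sigma$-finite algebras. This is the strongest result I know for general quantum inclusions.
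- **The inclusion $\mathbb C\subseteq M$.** Tomatsu [T] proved it for discrete $\mathbb G$, and Crann [Cr] under the approximation property.

This account and the references are from memory; I could not search the literature.

### What is new

**Theorem.** For every locally compact quantum group $\mathbb G$ and every inclusion $A\subseteq B$ of $\mathbb G$-algebras, the following are equivalent.

**(i)** There is an equivariant conditional expectation $E:B\to A$.

**(ii)** There is a net of linear contractions $T_i:L^2A\to L^2B$ with $\|T_i\zeta\|\to\|\zeta\|$ for all $\zeta$, such that
$$aT_i-T_ia\quad(a\in A),\qquad J_BT_i-T_iJ_A,\qquad V_B(1\otimes T_i)-(1\otimes T_i)V_A$$
all tend to zero strongly.

**(iii)** The assignments
$$a\mapsto a,\qquad J_BaJ_B\mapsto J_AaJ_A,\qquad V_B(\omega)\mapsto V_A(\omega)\qquad(a\in A,\ \omega\in M_*)$$
extend to a $*$-homomorphism between the C\*-algebras these operators generate on $L^2B$ and $L^2A$.

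Condition (iii) is equivariant weak containment, and (ii) gives the corresponding approximation of matrix coefficients. The new implication is (i)⇒(ii). It needs no compactness, discreteness, traciality or countability assumption.

Section 7 gives applications to representations, inner amenability and actions. Daws and Runde [DR] consider none of these, nor inclusions. Their own conjecture $(P_1)\Rightarrow(P_2)$ also follows, from the special case $\mathbb C\subseteq M$.

### Method

The key idea of [DR, Proposition 3.2 and Theorem 4.5] is to insert one extra convolution. A cut-down of the multiplicative unitary is a norm limit of finite tensors, so after convolution, pointwise invariance becomes uniform over all matrix levels.

We apply this idea to the involution of the crossed product. Its graph is described by infinite sums, through which a singular expectation cannot be passed. After one extra convolution the sums converge in norm, so the expectation preserves the graph (Section 3).

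We then recover $V_N$ from this graph by a variational formula of Pusz–Woronowicz type [PW] (Section 4), and pass to normal states by convexity (Section 5). The use of such self-polar forms to study singular expectations is due to Haagerup; see also [BMO].

## 2. Results used

Inner products are linear in the first variable. We write $\omega_{\eta,\zeta}=\langle\,\cdot\,\eta,\zeta\rangle$ and $\bar\omega(z)=\overline{\omega(z^*)}$. A vector $\eta\in H$ is also viewed as an operator $\mathbb C\to H$, with adjoint $\eta^*$.

Let $W$ be the left multiplicative unitary, and let $J,\nabla$ be the modular data of the left Haar weight. Let $\hat S=\hat J\hat\nabla^{1/2}$ be the Tomita operator of the dual left Haar weight, that is, the closure of $\hat\Lambda(z)\mapsto\hat\Lambda(z^*)$. Put $\hat F=\hat S^*=\hat J\hat S\hat J$. Both operators are involutions on their domains, and $\langle\hat S\eta,\zeta\rangle=\langle\hat F\zeta,\eta\rangle$.

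A *representation* is a unitary $Y\in M\bar\otimes\mathcal B(K)$ with $(\Delta\otimes\mathrm{id})Y=Y_{13}Y_{23}$.

We use two facts from Kustermans and Vaes [KV].

**(Q1)** $W$ is a representation and $\Delta(z)=W^*(1\otimes z)W$. Moreover, $W$ commutes with $\hat\nabla^{it}\otimes\nabla^{it}$, and $(\hat J\otimes J)W(\hat J\otimes J)=W^*$.

**(Q2)** For $\omega\in\mathcal B(H)_*$ put $c_\omega=(\mathrm{id}\otimes\omega)(W)$. Then $c_\omega\hat\Lambda(z)=\hat\Lambda((\omega\otimes\mathrm{id})\hat\Delta(z))$. Consequently,
$$c_{\bar\omega}\hat S\subseteq\hat Sc_\omega .$$

We use three facts from Vaes [V, Sections 3–4]. Let $N$ be a $\mathbb G$-algebra, and let $\Theta$ be a normal semifinite faithful (n.s.f.) weight on $N$, with GNS map $\Lambda:\mathcal N_\Theta\to L^2N$. The dual weight on the crossed product has GNS space $H\otimes L^2N$. Let $\tilde S=\tilde J_N\tilde\nabla^{1/2}$ be its Tomita operator.

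**(V1)** The vectors $\alpha(a^*)(\eta\otimes\Lambda(b))$, with $a,b\in\mathcal N_\Theta$ and $\eta\in D(\hat S)$, span a core for $\tilde S$, and
$$\tilde S\,\alpha(a^*)(\eta\otimes\Lambda(b))=\alpha(b^*)(\hat S\eta\otimes\Lambda(a)).$$

**(V2)** The conjugation $\tilde J_N$ does not depend on $\Theta$. The unitary $V_N=(\hat J\otimes J_N)\tilde J_N$ is a representation, and $\alpha(a)=V_N^*(1\otimes a)V_N$. (Vaes works with $U=V_N^*$.)

**(V3)** If $\alpha(a)=Y^*(1\otimes a)Y$ for a representation $Y\in M\bar\otimes N$, then $V_N=Y^cY$, where $Y^c=(\hat J\otimes J_N)Y^*(\hat J\otimes J_N)$.

Fact (V3) is Vaes's cocycle formula applied to the trivial action. It is used only in Section 7.

From (V2) and (Q1), writing $V=V_N$, we get
$$\tilde J_N=V^*(\hat J\otimes J_N),\qquad \tilde J_N\alpha(a)\tilde J_N=1\otimes J_NaJ_N,\tag{1}$$
$$V_{23}W_{12}V_{23}^*=W_{12}V_{13}.\tag{2}$$

## 3. Smoothing the graph of the involution

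Fix an orthonormal basis $(e_k)_{k\in I}$ of $H$. For a $\mathbb G$-algebra $N$, let $X_N$ be the space of columns $x=(x_k)_{k\in I}$ over $N$ for which $|x|^2:=\sum_kx_k^*x_k$ is bounded.

Equivalently, $X_N$ consists of the bounded operators $x:L^2N\to H\otimes L^2N$ satisfying $xn'=(1\otimes n')x$ for all $n'\in N'$. It is a weak\*-closed $(\mathcal B(H)\bar\otimes N)$-$N$-bimodule.

The column $(\alpha(x_k))_k$ is
$$(\mathrm{id}\otimes\alpha)(x)=V_{23}^*x_{13}V,\qquad\text{where }x_{13}=\sum_ke_k\otimes1\otimes x_k .$$
For $\zeta\in H$, define
$$L_\zeta(x)=(\zeta^*\otimes1\otimes1)\,W_{12}\,(\mathrm{id}\otimes\alpha)(x)\ \in\ \mathcal B(H)\bar\otimes N.$$
The *smoothed graph* is
$$\mathcal G_N=\{(x,y)\in X_N\times X_N:\ L_\zeta(x)^*=L_{\hat F\zeta}(y)\text{ for all }\zeta\in D(\hat F)\}.$$
It is weak\*-closed, since each $L_\zeta$ is weak\*-continuous. It is a complex vector space under $\lambda(x,y)=(\lambda x,\bar\lambda y)$.

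**Lemma 1.** Let $a,b\in N$.

(a) If $(x,y)\in\mathcal G_N$, then $(\alpha(a^*)xb,\ \alpha(b^*)ya)\in\mathcal G_N$.

(b) If $\eta\in D(\hat S)$, then $(\alpha(a^*)(\eta\otimes b),\ \alpha(b^*)(\hat S\eta\otimes a))\in\mathcal G_N$.

*Proof.* The action identity and (Q1) give $W_{12}(\mathrm{id}\otimes\alpha)(\alpha(a))=\alpha(a)_{23}W_{12}$. Hence $L_\zeta(\alpha(a)xb)=\alpha(a)L_\zeta(x)\alpha(b)$, which proves (a).

For (b) we may therefore take $a=b=1$. We have $L_\zeta(\eta\otimes1)=W(\omega_{\eta,\zeta})\otimes1$. For every $\omega\in\mathcal B(H)_*$, (Q2) gives
$$\bar\omega\big(W(\omega_{\hat S\eta,\hat F\zeta})\big)=\langle\hat Sc_\omega\eta,\hat F\zeta\rangle=\langle\zeta,c_\omega\eta\rangle=\bar\omega\big(W(\omega_{\eta,\zeta})^*\big).$$
Thus $(\eta\otimes1,\hat S\eta\otimes1)\in\mathcal G_N$. ∎

The next lemma is the Daws–Runde argument in column form.

**Lemma 2.** Let $\Phi:N_1\to N_2$ be an equivariant ucp map. For $x\in X_{N_1}$ put $\Phi x=(\Phi(x_k))_k$. Then $\Phi x\in X_{N_2}$ and $|\Phi x|^2\le\Phi(|x|^2)$. Moreover,
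$$(x,y)\in\mathcal G_{N_1}\ \Longrightarrow\ (\Phi x,\Phi y)\in\mathcal G_{N_2}.$$

*Proof.* For finite $I_0\subseteq I$, the Schwarz inequality gives
$$\sum_{k\in I_0}\Phi(x_k)^*\Phi(x_k)\le\Phi\Big(\sum_{k\in I_0}x_k^*x_k\Big)\le\Phi(|x|^2).$$
This proves the first two assertions.

Fix $\zeta,\beta,\gamma\in H$ and expand $\Omega:=W^*(\zeta\otimes\gamma)=\sum_ke_k\otimes\gamma_k$. Then
$$(\omega_{\beta,\gamma}\otimes\mathrm{id})L_\zeta(x)=(\Omega^*\otimes1)\,(\mathrm{id}\otimes\alpha)(x)\,(\beta\otimes1).$$
Truncating $\Omega$ gives
$$\Big\|(\omega_{\beta,\gamma}\otimes\mathrm{id})L_\zeta(x)-\sum_{k\in I_0}(\omega_{\beta,\gamma_k}\otimes\mathrm{id})\alpha(x_k)\Big\|\le\|x\|\,\|\beta\|\Big(\sum_{k\notin I_0}\|\gamma_k\|^2\Big)^{1/2}.$$
So the finite sums converge in norm, and the same holds for $\Phi x$. Applying equivariance to the finite sums and taking norm limits, we obtain
$$\Phi\big((\omega_{\beta,\gamma}\otimes\mathrm{id})L_\zeta(x)\big)=(\omega_{\beta,\gamma}\otimes\mathrm{id})L_\zeta(\Phi x).$$

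Membership of $(x,y)$ in the smoothed graph is equivalent to the equations
$$\big[(\omega_{\beta,\gamma}\otimes\mathrm{id})L_\zeta(x)\big]^*=(\omega_{\gamma,\beta}\otimes\mathrm{id})L_{\hat F\zeta}(y)\qquad(\beta,\gamma\in H,\ \zeta\in D(\hat F)).$$
Applying $\Phi$ to these equations finishes the proof. ∎

We now remove the smoothing. Put $\ell_\zeta(x)=(\zeta^*\otimes1)Vx\in\mathcal B(L^2N)$.

**Lemma 3.** If $(x,y)\in\mathcal G_N$, then $\ell_\zeta(x)^*=\ell_{\hat F\zeta}(y)$ for all $\zeta\in D(\hat F)$.

*Proof.* By (2),
$$VL_\zeta(x)V^*=(\zeta^*\otimes1\otimes1)W_{12}V_{13}x_{13}.$$
Slicing with $\omega\in\mathcal B(H)_*$ gives $(\omega\otimes\mathrm{id})(VL_\zeta(x)V^*)=\ell_{c_\omega^*\zeta}(x)$. The definition of $\mathcal G_N$ therefore yields
$$\ell_{c_\omega^*\zeta}(x)^*=\ell_{c_{\bar\omega}^*\hat F\zeta}(y)\qquad(\zeta\in D(\hat F)).$$
Taking adjoints in (Q2) shows that $c_\omega^*\zeta\in D(\hat F)$ and $\hat Fc_\omega^*\zeta=c_{\bar\omega}^*\hat F\zeta$. So the required identity holds on
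$$\mathcal D=\operatorname{span}\{c_\omega^*\zeta:\ \omega\in\mathcal B(H)_*,\ \zeta\in D(\hat F)\}.$$

The space $\mathcal D$ is dense in $H$: a vector orthogonal to it is killed by every $c_\omega$, and hence is zero because $W$ is unitary. By (Q1), conjugation by $\hat\nabla^{it}$ permutes the operators $c_\omega$, so $\mathcal D$ is invariant under $\hat\nabla^{it}$.

A subspace of $D(\hat\nabla^{-1/2})$ that is dense in $H$ and invariant under all $\hat\nabla^{it}$ is a core for $\hat\nabla^{-1/2}$. Thus $\mathcal D$ is a core for $\hat F=\hat J\hat\nabla^{-1/2}$. Since $\|\ell_\zeta(x)\|\le\|\zeta\|\|x\|$, the identity extends to $D(\hat F)$. ∎

## 4. A variational formula

For any state $\mu$ on $N$, normal or not, and for $x\in X_N$ and $t>0$, define
$$K^N_t(\mu,x)=\inf_{(u,v)\in\mathcal G_N}\mu\big(t|x-u|^2+|v|^2\big).$$
This is nondecreasing in $t$. If $(x,y)\in\mathcal G_N$, testing with $(0,0)$ and $(x,y)$ gives
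$$0\le K_t^N(\mu,x)\le\min\{t\|x\|^2,\|y\|^2\}.\tag{3}$$

**Proposition 4.** For every normal state $\theta$ on $N$ and every $(x,y)\in\mathcal G_N$,
$$\langle\tilde J_N\,y\xi_\theta,\ x\xi_\theta\rangle=\frac1\pi\int_0^\infty K_t^N(\theta,x)\,t^{-3/2}\,dt.$$

*Proof.* Write $\xi=\xi_\theta$ and $\tilde J=\tilde J_N$, and let $p$ be the support of $\theta$. Choose an n.s.f. weight $\theta'$ on $(1-p)Np^\perp$, where $p^\perp=1-p$, and put $\Theta=\theta+\theta'(p^\perp\cdot p^\perp)$. This is an n.s.f. weight with $p$ in its centralizer. We have $\Lambda(p)=\xi$ and
$$a\xi=\Lambda(ap)=J_NpJ_N\Lambda(a)\qquad(a\in\mathcal N_\Theta).\tag{4}$$

Let $\tilde S$ and $\tilde\nabla$ be associated with $\Theta$. The projections
$$P=\alpha(p),\qquad P'=1\otimes J_NpJ_N=\tilde JP\tilde J$$
commute, and $P'w\xi=w\xi$ for all $w\in X_N$.

*Step 1. If $(u,v)\in\mathcal G_N$, then $Pu\xi\in D(\tilde S)$ and $\tilde SPu\xi=Pv\xi$.*

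By Lemma 1(a), we may assume $u=Pup$ and $v=Pvp$. Let $\Xi=\alpha(a^*)(\eta\otimes\Lambda(b))$ be as in (V1). By (1),
$$\tilde J\Xi=(1\otimes J_Na^*J_N)V^*(\hat J\eta\otimes J_N\Lambda(b)).$$
By (4), $(1\otimes J_NaJ_N)v\xi=vJ_Na\xi=vpJ_N\Lambda(a)=vJ_N\Lambda(a)$. Therefore
$$\langle v\xi,\tilde J\Xi\rangle=\langle\ell_{\hat J\eta}(v)J_N\Lambda(a),\,J_N\Lambda(b)\rangle.$$
The same computation, with the formula for $\tilde S\Xi$ in (V1), gives
$$\langle u\xi,\tilde J\tilde S\Xi\rangle=\langle\ell_{\hat J\hat S\eta}(u)J_N\Lambda(b),\,J_N\Lambda(a)\rangle.$$
Since $\hat F\hat J\hat S\eta=\hat J\eta$, Lemma 3 shows that these two numbers are complex conjugates. As $\tilde S^*\tilde J=\tilde J\tilde S$, this says
$$\langle\tilde S^*\tilde J\Xi,\,u\xi\rangle=\langle v\xi,\,\tilde J\Xi\rangle.$$
The vectors $\tilde J\Xi$ span a core for $\tilde S^*$. Hence $u\xi\in D(\tilde S)$ and $\tilde Su\xi=v\xi$.

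*Step 2. With $\Xi_0=Px\xi$,*
$$K_t^N(\theta,x)=\inf_{\Xi\in D(\tilde S)}\big(t\|\Xi_0-\Xi\|^2+\|\tilde S\Xi\|^2\big).\tag{5}$$

For $(u,v)\in\mathcal G_N$ we have
$$\theta(t|x-u|^2+|v|^2)\ge t\|\Xi_0-Pu\xi\|^2+\|Pv\xi\|^2 .$$
Together with Step 1, this proves "$\ge$".

For "$\le$", it suffices to consider $\Xi=\sum_j\alpha(a_j^*)(\eta_j\otimes\Lambda(b_j))$ in the core from (V1). Put
$$u=(1-P)x+\sum_j\alpha(pa_j^*)(\eta_j\otimes b_jp),\qquad v=y(1-p)+\sum_j\alpha(pb_j^*)(\hat S\eta_j\otimes a_jp).$$
Then $(u,v)\in\mathcal G_N$ by Lemma 1. By (4),
$$(x-u)\xi=PP'(\Xi_0-\Xi),\qquad v\xi=PP'\tilde S\Xi .$$
This proves (5).

*Step 3.* By the spectral theorem, the infimum in (5) is attained at $\Xi=t(t+\tilde\nabla)^{-1}\Xi_0$ and equals $\langle t\tilde\nabla(t+\tilde\nabla)^{-1}\Xi_0,\Xi_0\rangle$. Also
$$\frac1\pi\int_0^\infty\frac{t\lambda}{t+\lambda}\,t^{-3/2}\,dt=\lambda^{1/2}\qquad(\lambda\ge0).$$
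By Tonelli's theorem and Step 1, the right side of the proposition is
$$\langle\tilde\nabla^{1/2}\Xi_0,\Xi_0\rangle=\langle\tilde JPy\xi,Px\xi\rangle.$$
Finally, $\tilde JP=P'\tilde J$, and $P'$ fixes $x\xi$ and $y\xi$. Hence
$$\langle\tilde JPy\xi,Px\xi\rangle=\langle\tilde Jy\xi,Px\xi\rangle=\langle\tilde JP'y\xi,x\xi\rangle=\langle\tilde Jy\xi,x\xi\rangle.\qquad∎$$

## 5. Approximating a singular state

Let $B$ be a von Neumann algebra. For a nonempty set $C\subseteq B^+$ and a positive functional $\nu$, put $\sigma_C(\nu)=\inf_{b\in C}\nu(b)$.

**Lemma 5.** For every state $\mu$ on $B$, there is a net of normal states $\theta_i$ such that $\sigma_C(\theta_i)\to\sigma_C(\mu)$ for every nonempty weak\*-closed convex set $C\subseteq B^+$. In particular, taking singletons, $\theta_i\to\mu$ weak\*.

*Proof.* It suffices to treat finitely many sets $C_1,\dots,C_n$, since the final net can be indexed by finite families and tolerances. Put
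$$C=C_1+\dots+C_n+B^+.$$
The summands of a bounded net in $C$ are positive, hence bounded. Weak\* compactness and the Krein–Šmulian theorem therefore show that $C$ is weak\*-closed. On positive functionals, $\sigma_C=\sum_j\sigma_{C_j}$.

Consider the convex cone
$$D=\{(\theta,r)\in B_*^+\times\mathbb R:\ r\le\sigma_C(\theta)\}.$$
We claim that $(\mu,\sigma_C(\mu))$ lies in its weak\* closure in $B^*_{\rm sa}\times\mathbb R$. Otherwise, Hahn–Banach gives $b=b^*\in B$ and $s\in\mathbb R$ such that
$$\theta(b)\ge sr\quad\text{for all }(\theta,r)\in D,\qquad\mu(b)<s\,\sigma_C(\mu).$$
Since $(0,-1)\in D$, we have $s\ge0$. If $s=0$, then $b\ge0$ and $\mu(b)<0$, which is impossible. So we may take $s=1$.

Then $\mu(b)<\sigma_C(\mu)$, so $b\notin C$. As $C$ is weak\*-closed and convex, some normal hermitian functional $\theta$ satisfies $\theta(b)<\inf_C\theta$. This $\theta$ is positive because $C+B^+=C$. That contradicts $\theta(b)\ge\sigma_C(\theta)$ and proves the claim.

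We thus have normal positive functionals $\theta_i\to\mu$ weak\* with
$$\liminf_i\sum_j\sigma_{C_j}(\theta_i)\ge\sum_j\sigma_{C_j}(\mu).$$
Since $\theta_i(1)\to1$, we may normalize them to be states. Each $\sigma_{C_j}$ is an infimum of weak\*-continuous functions, so $\limsup_i\sigma_{C_j}(\theta_i)\le\sigma_{C_j}(\mu)$. These inequalities together force convergence for each $j$. ∎

**Lemma 6.** If $B$ is a $\mathbb G$-algebra, any net as in Lemma 5 satisfies $K_t^B(\theta_i,x)\to K_t^B(\mu,x)$ for all $x\in X_B$ and $t>0$.

*Proof.* We have $K_t^B(\,\cdot\,,x)=\sigma_C$, where
$$C=\{b\in B^+:\ b\ge t|x-u|^2+|v|^2\text{ for some }(u,v)\in\mathcal G_B\}.$$
This set is convex because $u\mapsto u^*u$ is operator convex.

Let $b_j\to b$ weak\* be a bounded net in $C$, with witnesses $(u_j,v_j)$. The witnesses are bounded, so a subnet converges weak\* to some $(u,v)\in\mathcal G_B$. For $\zeta\in L^2B$, weak lower semicontinuity of the norm gives
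$$t\|(x-u)\zeta\|^2+\|v\zeta\|^2\le\lim_j\langle b_j\zeta,\zeta\rangle=\langle b\zeta,\zeta\rangle.$$
Hence $b\in C$. By Krein–Šmulian, $C$ is weak\*-closed, so Lemma 5 applies. ∎

## 6. Proof of the Theorem

**Proposition 7.** Assume (i), and let $\phi$ be a normal state on $A$. There are normal states $\theta_i$ on $B$, converging weak\* to $\phi\circ E$, whose vectors $\xi_i=\xi_{\theta_i}$ satisfy
$$\langle\tilde J_B(\eta\otimes a\xi_i),\ \eta'\otimes b\xi_i\rangle\to\langle\tilde J_A(\eta\otimes a\xi_\phi),\ \eta'\otimes b\xi_\phi\rangle,\tag{6}$$
$$\langle J_Ba\xi_i,\ b\xi_i\rangle\to\langle J_Aa\xi_\phi,\ b\xi_\phi\rangle\tag{7}$$
for all $a,b\in A$ and $\eta,\eta'\in H$.

*Proof.* Take the net from Lemma 5 for $\mu=\phi\circ E$. Regard columns over $A$ as columns over $B$. Lemma 2, applied to the inclusion and to $E$, shows that $\mathcal G_A\subseteq\mathcal G_B$ and that $E$ maps $\mathcal G_B$ into $\mathcal G_A$. For $x\in X_A$ and $(u,v)\in\mathcal G_B$, it also gives
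$$\mu(t|x-u|^2+|v|^2)\ge\phi(t|x-Eu|^2+|Ev|^2).$$
Hence $K_t^B(\mu,x)=K_t^A(\phi,x)$. By Lemma 6,
$$K_t^B(\theta_i,x)\to K_t^A(\phi,x)\qquad(x\in X_A,\ t>0).$$

Now let $(x,y)\in\mathcal G_A$. We may integrate this limit against $t^{-3/2}dt$, even though it is a limit of a net. Indeed, (3) makes the contributions near $0$ and $\infty$ uniformly small. Partition the remaining compact interval into intervals of $t^{-3/2}dt$-measure at most $\varepsilon$. By monotonicity and (3), each integral there differs from its lower sum by at most $\varepsilon\|y\|^2$. The lower sums involve only finitely many values of $t$, so they converge.

Proposition 4 now gives
$$\langle\tilde J_By\xi_i,x\xi_i\rangle\to\langle\tilde J_Ay\xi_\phi,x\xi_\phi\rangle\qquad((x,y)\in\mathcal G_A).$$
The forms $((x,y),(x',y'))\mapsto\langle\tilde J_By\xi_i,x'\xi_i\rangle$ are sesquilinear on $\mathcal G_A$. By polarization, they converge to the corresponding form for $A$ and $\phi$.

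For $\eta,\eta'\in D(\hat S)$, Lemma 1(b) allows us to take
$$(x,y)=\big(\alpha(a^*)(\hat S\eta\otimes1),\ \eta\otimes a\big),\qquad(x',y')=\big(\eta'\otimes b,\ \alpha(b^*)(\hat S\eta'\otimes1)\big).$$
This gives (6) for such $\eta,\eta'$, and then for all $\eta,\eta'$ by boundedness.

The net in Lemma 5 depends only on $B$ and $\mu$. We can therefore repeat the argument with the same net and the trivial quantum group, for which $\tilde J_N=J_N$. This gives (7). ∎

### (i) ⇒ (ii)

Let $q$ be a nonzero finite-rank projection on $L^2A$, and let $\zeta_1,\dots,\zeta_n$ be an orthonormal basis of its range. Define a normal state on $A$ by
$$\phi(a)=\frac1n\sum_k\langle aJ_A\zeta_k,J_A\zeta_k\rangle.$$
The map $a\xi_\phi\mapsto aJ_A\zeta_k$ is bounded. Extended by zero on $(A\xi_\phi)^\perp$, it defines an element $a_k'\in A'$. Thus $\zeta_k=a_k\xi_\phi$, where $a_k=J_Aa_k'J_A\in A$.

Take $\xi_i$ from Proposition 7. Define $T_i\zeta_k=a_k\xi_i$ and $T_i(1-q)=0$. Since $\theta_i|_A\to\phi$, the finite Gram matrices converge, so $\|T_i\|\to1$. After rescaling, we may assume the $T_i$ are contractions. Proposition 7 gives the weak operator limits
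$$T_i^*aT_i\to qaq\quad(a\in A),\qquad T_i^*J_BT_i\to qJ_Aq,$$
$$(1\otimes T_i)^*\tilde J_B(1\otimes T_i)\to(1\otimes q)\tilde J_A(1\otimes q).$$
Let $q$ increase to $1$. Taking the iterated limit in the product of the weak operator topologies, we obtain a single net of contractions with
$$T_i^*aT_i\to a,\qquad T_i^*J_BT_i\to J_A,\qquad(1\otimes T_i)^*\tilde J_B(1\otimes T_i)\to\tilde J_A .$$
The case $a=1$ gives $\|T_i\zeta\|\to\|\zeta\|$.

Suppose $Q_A,Q_B$ are both unitary or both antiunitary, and $R_i$ are contractions with $R_i^*Q_BR_i\to Q_A$ weakly. Then
$$\|Q_BR_i\zeta-R_iQ_A\zeta\|^2\le2\|\zeta\|^2-2\operatorname{Re}\langle R_i^*Q_BR_i\zeta,Q_A\zeta\rangle\to0.$$
Apply this to the unitaries of $A$, to $(J_A,J_B)$, and to $(\tilde J_A,\tilde J_B)$. Strong asymptotic intertwining is preserved by sums and products. Since unitaries span $A$ and $V_N=(\hat J\otimes J_N)\tilde J_N$, we obtain (ii).

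### (ii) ⇒ (iii)

By unitarity, $1\otimes T_i$ also asymptotically intertwines $V_A^*$ and $V_B^*$. Every $\omega\in M_*$ is a vector functional on $H$. Hence $T_i$ asymptotically intertwines all the generators in (iii) and their adjoints.

Let $w$ be a $*$-polynomial in the generators, with values $w_A$ on $L^2A$ and $w_B$ on $L^2B$. Then
$$\|w_A\zeta\|=\lim_i\|T_iw_A\zeta\|=\lim_i\|w_BT_i\zeta\|\le\|w_B\|\,\|\zeta\|.$$
This proves (iii).

### (iii) ⇒ (i)

This direction is known [DD1]; we include a proof. By Arveson's theorem, the homomorphism extends to a ucp map $\Psi:\mathcal B(L^2B)\to\mathcal B(L^2A)$. The generators lie in its multiplicative domain. Since $B$ commutes with $J_BAJ_B$, we get $\Psi(B)\subseteq(J_AAJ_A)'=A$. So $E=\Psi|_B$ is a conditional expectation onto $A$.

For $\eta\in H$ and $0\le b\le1$ in $B$,
$$(\omega_{\eta,\eta}\otimes\mathrm{id})\alpha(b)=\sum_kV_B(\omega_{\eta,e_k})^*\,b\,V_B(\omega_{\eta,e_k}).$$
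Applying $\Psi$ to the finite partial sums and taking the supremum gives
$$E\big((\omega_{\eta,\eta}\otimes\mathrm{id})\alpha(b)\big)\ge(\omega_{\eta,\eta}\otimes\mathrm{id})\alpha(E(b)).$$
The same inequality for $1-b$ forces equality. By linearity and polarization, $E$ is equivariant. ∎

## 7. Consequences

A representation $Y$ has *almost invariant vectors* if there is a net of unit vectors $\xi_i$ with $\|Y(\eta\otimes\xi_i)-\eta\otimes\xi_i\|\to0$ for all $\eta\in H$. An *invariant state* is an equivariant ucp map to $\mathbb C$.

**Corollary 8.** A $\mathbb G$-algebra $B$ has an invariant state if and only if $V_B$ has almost invariant vectors. These can be chosen in the positive cone of $L^2B$.

*Proof.* Apply (6) with $A=\mathbb C$, $a=b=1$ and $\eta=\hat J\eta'$. By (1),
$$\langle V_B^*(\eta'\otimes\xi_i),\eta'\otimes\xi_i\rangle\to\|\eta'\|^2,$$
which is almost invariance. Conversely, any weak\* cluster point of the vector states of an almost invariant net is invariant, by (V2). ∎

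Following [BT], a representation $Y$ on $K$ is *amenable* if the action $b\mapsto Y^*(1\otimes b)Y$ on $\mathcal B(K)$ has an invariant state. Its conjugate on $\bar K$ is $\bar Y=(R\otimes\top)(Y)$, where $R(z)=\hat Jz^*\hat J$ is the unitary antipode and $\top$ is transposition.

**Corollary 9 (Bekka's theorem for quantum groups).** A representation $Y$ is amenable if and only if the tensor product representation $\bar Y_{13}Y_{12}$ has almost invariant vectors.

*Proof.* On $L^2\mathcal B(K)=K\otimes\bar K$, fact (V3) gives $V_{\mathcal B(K)}=\bar Y_{13}Y_{12}$. Apply Corollary 8. ∎

Following Crann [Cr], $\mathbb G$ is *inner amenable* if the action $z\mapsto W^*(1\otimes z)W$ on $L^\infty(\hat{\mathbb G})$ has an invariant state. It is *strongly inner amenable* if the conjugation representation $W^cW$ has almost invariant vectors, where $W^c=(\hat J\otimes\hat J)W^*(\hat J\otimes\hat J)$. The order of the factors is immaterial, since conjugation by $1\otimes\hat JJ$ exchanges them.

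**Corollary 10.** Inner amenability and strong inner amenability are equivalent for every locally compact quantum group.

*Proof.* Apply (V3) with $N=L^\infty(\hat{\mathbb G})$ and $Y=W$, and then Corollary 8. ∎

An action on $A$ is *amenable*, or *strongly amenable*, if the inclusion $\alpha(A)\subseteq M\bar\otimes A$ is so. Here $M\bar\otimes A$ carries the action $\Delta\otimes\mathrm{id}$.

**Corollary 11.** Every amenable action is strongly amenable. Its canonical implementation is weakly contained in the regular representation:
$$\|V_A(\omega)\|\le\|W(\omega)\|\qquad(\omega\in M_*).$$

*Proof.* The first assertion is the Theorem for $B=M\bar\otimes A$. It gives $\|V_A(\omega)\|\le\|V(\omega)\|$, where $V=V_B$.

Let $Y\in B\bar\otimes\mathcal B(H)$ be the image of $W$ under the embedding $M\to M\otimes1\subseteq B$ in its first leg. On $H\otimes L^2B\otimes H$ we have $V_{12}^*Y_{23}V_{12}=W_{13}Y_{23}$, so
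$$Y_{23}V_{12}Y_{23}^*=V_{12}W_{13}.$$
Conjugate by $\hat J\otimes J_B\otimes J$ and take adjoints. With $Z=(J_B\otimes J)Y(J_B\otimes J)$, facts (Q1), (1) and (2) give
$$Z_{23}V_{12}Z_{23}^*=W_{13}V_{12}=V_{32}W_{13}V_{32}^*.$$
Slicing the first leg shows that $\|V(\omega)\|=\|W(\omega)\|$. ∎

**Corollary 12.** $\mathbb G$ is amenable if and only if $\hat{\mathbb G}$ is co-amenable. Consequently, the properties $(P_1)$ and $(P_2)$ of Daws and Runde are equivalent.

*Proof.* Amenability of $\mathbb G$ is amenability of its action on $\mathbb C$. Corollary 11 then gives $|\omega(1)|\le\|W(\omega)\|$. So $W(\omega)\mapsto\omega(1)$ extends to a bounded counit on $C_0(\hat{\mathbb G})$, which is equivalent to co-amenability of $\hat{\mathbb G}$ [BT, Theorem 3.1]. The converse is [BT, Theorem 3.2].

Finally, by [DR, Theorems 4.5 and 5.4], $(P_1)$ is equivalent to amenability of $\mathbb G$, and $(P_2)$ to co-amenability of $\hat{\mathbb G}$. ∎
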